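# Surface and acyclic cluster algebras are determined by their underlying rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unistructurality says that the set of cluster variables determines the clusters. We prove that the ring alone determines the cluster variables and the clusters, up to units, for cluster algebras from marked surfaces, for acyclic skew-symmetrizable cluster algebras, and for cluster algebras with dense $g$-vector fan. Arbitrary geometric coefficients are allowed. With trivial coefficients this solves the ring isomorphism problem and gives the full automorphism group. For an arbitrary skew-symmetrizable matrix we prove a finite criterion that strengthens the unistructurality theorem of Cao and Li.

## 1. Introduction

### Conventions

Let $k$ be a field of characteristic $0$. A seed consists of variables $x_1,\dots,x_m$, of which the first $n$ are mutable, and an $m\times n$ integer matrix $\tilde B=(b_{ij})$ whose top $n\times n$ part $B$ is skew-symmetrizable. Put $\hat y_j=\prod_{i\le m}x_i^{b_{ij}}$. The cluster algebra $A$ is the $k$-algebra generated by the cluster variables, the frozen variables and the inverses of the frozen variables. "Cluster variable" always means a mutable one.

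We make no rank assumption, but we assume throughout that extended exchange matrices have no zero column. A zero column only splits off a factor $\mathbb Z[x,2/x]$, whose variable becomes a unit over $k$. Among unpunctured surfaces this excludes only the square with trivial coefficients.

For a seed $t$ put $L_t=k[x_{1;t}^{\pm1},\dots,x_{m;t}^{\pm1}]\supseteq A$. A *chart* of $A$ is a localization $L=A[1/f]$, with $f\in A$, that is a Laurent polynomial ring $k[z_1^{\pm1},\dots,z_m^{\pm1}]$. Each $L_t$ is a chart.

Two cluster structures with the same cluster algebra $A$ are *equivalent* if they have the same rank and their seeds can be matched, compatibly with mutation, so that
$$L'_t=L_t,\qquad x'_{i;t}\in A^\times x_{i;t},\qquad \hat y'_{i;t}=\hat y_{i;t}^{\,\pm1}\qquad(i\le n),$$
with the sign constant on each connected component of $B_t$. Then $B'_t=B_t$ up to a sign on each component. This is Fraser's quasi-equivalence [Fr], with scalars and reversal of components allowed.

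### Previous results

Assem, Schiffler and Shramchenko [ASS2] conjectured that two cluster algebras with the same set of cluster variables have the same clusters. They proved this in Dynkin type and in rank 2. Bazier-Matte [BM] proved it in type $\tilde A$, and Bazier-Matte and Plamondon [BP] for unpunctured surfaces. The best general result is due to Cao and Li [CL1], who proved it for all skew-symmetrizable cluster algebras.

These theorems take the whole set of cluster variables as given. Starting from the ring only, Blanc and Dolgachev [BD] computed the automorphism groups in rank 2. Marché and Simon [MS] solved an analogous problem for character varieties of closed surfaces, using valuations.

### New results

**Theorem A.** *Suppose that one of the following holds:*

* *(a) $B$ is mutation equivalent to an acyclic matrix;*
* *(b) the union of the $g$-vector cones of $B$ is dense in $\mathbb R^n$;*
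* *(c) $B$ comes from a triangulation of a connected marked surface, with or without punctures.*

*Then every chart of $A$ equals $L_t$ for some seed $t$. Every skew-symmetrizable cluster structure whose cluster algebra is $A$ is equivalent to the given one.*

The second structure is not assumed to satisfy (a), (b) or (c), or to share any variable with the first. By [FeST] and [PY], the theorem covers all connected mutation-finite quivers outside the classes $X_6$ and $X_7$. It also covers all wild acyclic types.

**Corollary B.** *Let $R$ be $\mathbb Z$ or $k$, and let $A_R(B)$ be the cluster algebra over $R$ with trivial coefficients. Let $B$ be as in Theorem A.*

1. *For any skew-symmetrizable $B'$, we have $A_R(B)\cong A_R(B')$ as $R$-algebras if and only if $B'$ is mutation equivalent to $B$, up to renumbering and a sign on each component.*
2. *Let $T=\{s\in(R^\times)^n:\prod_i s_i^{b_{ij}}=1\text{ for all }j\}$ act by $x_i\mapsto s_ix_i$, and let $\operatorname{Aut}_{cl}$ be the group of cluster automorphisms of [ASS1]. Then*
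$$\operatorname{Aut}_R A_R(B)=T\rtimes\operatorname{Aut}_{cl}.$$

The next theorem applies to every $B$. Recall that $B$ has a *reddening sequence* if the negative orthant is a $g$-vector cone.

**Theorem C.** *Let $B$ be any skew-symmetrizable matrix and $L=k[z_1^{\pm1},\dots,z_m^{\pm1}]$ a chart. Suppose that*

* *(i) $B$ has a reddening sequence, or*
* *(ii) the $z_i$ and the $x_i$ are subtraction-free rational expressions in each other.*

*Then the cluster variables that are invertible in $L$ all lie in one cluster. If there are at least $n-2$ of them, then $L=L_t$ for some seed $t$.*

**Corollary D.** *Let $B$ be any skew-symmetrizable matrix.*

1. *A set of $n$ cluster variables is a cluster if and only if every cluster variable is a Laurent polynomial in them and the frozen variables, with nonnegative integer coefficients. If $B$ has a reddening sequence, the condition on the coefficients can be dropped.*
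2. *Let $z$ be one extended cluster of a second cluster structure on $A$, and assume (i) or (ii). If $z$ contains $n-2$ cluster variables of the first structure, up to units, then the two structures are equivalent.*

If two structures have the same cluster variables and frozen variables, then they have the same ring and (ii) holds. So Corollary D contains the theorem of Cao and Li for geometric coefficients. Part 2 replaces the coincidence of all cluster variables by that of $n-2$ of them.

To my knowledge these results are new, apart from the cases just cited. I do not prove Theorem A for all $B$. It is false for upper cluster algebras, by Zhou's example for the once-punctured torus [Zh].

### Method

We show that a chart has the same logarithmic volume form as the cluster tori. This forces its monomials to have minimal Newton polytopes. Valuative independence of theta functions, which we quote from the preprint [CMMM], then attaches to the chart an open cone in $\mathbb R^n$. It remains to show that this cone meets a $g$-vector cone.

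## 2. One common chart suffices

Let $P_j=x_{j;t}\,x_{j;\mu_jt}$ be the exchange binomial at a seed $t$. It is a sum of two distinct monomials not involving $x_{j;t}$, and their ratio is $\hat y_{j;t}$.

**Lemma 2.1.**

1. *A monomial $x_t^b$, $b\in\mathbb Z^m$, lies in $A$ if and only if $b_1,\dots,b_n\ge0$. The units of $A$ are the nonzero scalar multiples of frozen monomials (cf. [GLS]).*
2. *If $L$ is a chart and some $x_t^b$ with $b_1,\dots,b_n>0$ is a unit of $L$, then $L=L_t$.*

*Proof.* (1) In $L_{\mu_jt}$, the element $x_t^b$ is a unit times $P_j^{b_j}$, and $P_j$ is not a unit. So $x_t^b\in A$ forces $b_j\geq0$. The converse is clear. A unit of $A$ is a unit of $L_t$, which gives the second claim.

(2) Every $x_{i;t}$ is a unit of $L$, hence a scalar times a monomial in $z$. These elements generate the field $k(z)$, so their exponent matrix is unimodular. ∎

The next lemma is a variant of a result of Cao, Li, Liu and Pan [CLLP].

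**Lemma 2.2.** *Two cluster structures on $A$ with $L_t=L'_{t'}$ for one pair of seeds are equivalent.*

*Proof.* Drop the subscripts $t,t'$ on the variables. By Lemma 2.1, the monoid $(A\cap L_t^\times)/A^\times$ is free on the cluster variables of $t$, and also on those of $t'$. So the ranks agree, and after renumbering $x'_i\in A^\times x_i$ for $i\le n$.

Fix $j\le n$. The ring $R_j=k[x_i^{\pm1}:i\ne j]$ is then the same for both seeds. We have
$$P'_j/x'_j\in A\subseteq L_{\mu_jt}=R_j[(P_j/x_j)^{\pm1}].$$
Comparing degrees in $x_j$ shows that $P_j$ divides $P'_j$ in $R_j$. By symmetry, they differ by a unit of $R_j$. Hence $L_{\mu_jt}=L'_{\mu_jt'}$ and $\hat y'_j=\hat y_j^{\varepsilon_j}$ with $\varepsilon_j=\pm1$.

It follows that $b'_{ij}=\varepsilon_jb_{ij}$ for $i,j\le n$. Sign-skew-symmetry gives $\varepsilon_i=\varepsilon_j$ whenever $b_{ij}\neq0$. Now repeat the argument at the adjacent seeds. ∎

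## 3. Volume forms and Newton polytopes

Fix a chart $L=k[z_1^{\pm1},\dots,z_m^{\pm1}]$. The form $\Omega=d\log x_1\wedge\dots\wedge d\log x_m$ changes only by a sign under mutation. Write
$$\Omega=J\,d\log z_1\wedge\dots\wedge d\log z_m,\qquad J=\det\Big(\frac{z_j}{x_i}\frac{\partial x_i}{\partial z_j}\Big)\neq0 .$$
Call $L$ *volume preserving* if $J\in k$.

For $w\in\mathbb R^m$, the *monomial valuation* of weight $w$ in the variables $z$ is given by
$$\nu_w\Big(\sum c_az^a\Big)=\min\{w\cdot a:c_a\ne0\}.$$
Call $w$ *generic* if its entries are linearly independent over $\mathbb Q$. Generic weights are dense, so

$$u\in L\ \text{ and }\ \nu_w(u)\ge0\text{ for all generic }w\quad\Longrightarrow\quad u\in k.\tag{3.1}$$

For generic $w$, write $x_i=c_iz^{a_i}(1+\epsilon_i)$ with $c_i\in k^\times$ and $\nu_w(\epsilon_i)>0$. The operators $z_j\partial/\partial z_j$ do not decrease $\nu_w$. Therefore

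$$\nu_w\big(J-\det(a_1,\dots,a_m)\big)>0.\tag{3.2}$$

Let $N_t(u)\subset\mathbb R^m$ denote the Newton polytope of $u\in L_t$ in the variables $x_t$. For the initial seed write $N(u)$. The following lemma is an elementary form of the fact that the tropicalization of a log Calabi–Yau variety depends only on its volume form [GHK, §1].

**Lemma 3.1.** *Let $L$ be volume preserving. Let $u,h\in A$ be nonzero, with $h$ a unit of $L$. If $N_t(u)\subseteq N_t(h)$ for some seed $t$, then $u\in k^\times h$.*

*Proof.* Take $t$ as initial seed and let $w$ be generic. Since $J\in k^\times$, (3.2) gives $\det(a_1,\dots,a_m)\ne0$. So the numbers $\nu_w(x_i)=w\cdot a_i$ are linearly independent over $\mathbb Q$, and distinct monomials in $x$ have distinct values.

Hence the value of $\nu_w$ on an element of $L_t$ is the minimum of a fixed linear form on its Newton polytope. Thus $\nu_w(u/h)\ge0$. Apply (3.1) to $u/h\in L$. ∎

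**Lemma 3.2.** *If $L$ is not volume preserving, then $L$ has a prime element $\varpi$ such that, for every seed $t$, the valuation $\nu=\operatorname{ord}_\varpi$ is a monomial valuation in $x_t$ with nonzero weight.*

*Proof.* By (3.2), $\nu_w(J)\ge0$ for all generic $w$. By (3.1), $J\notin L$. So $\Omega$ has a pole along some prime $\varpi$ of $L$.

Fix $t$. The vector $(\nu(x_{i;t}))_i$ is nonzero, since otherwise $\Omega$ would be regular along $\varpi$. Choose a basis $s_1,\dots,s_m$ of the group of monomials in $x_t$ with $\nu(s_1)=e>0$ and $\nu(s_i)=0$ for $i\geq2$. Along $\varpi$ we have
$$\Omega=\pm e\,\frac{d\varpi}{\varpi}\wedge\eta+(\text{a regular form}),\qquad\eta=d\log s_2\wedge\dots\wedge d\log s_m .$$
Since $\Omega$ has a pole, $\eta$ restricts to a nonzero form on $\{\varpi=0\}$. So the residues of $s_2,\dots,s_m$ are algebraically independent.

Every nonzero $h\in k[s_2^{\pm1},\dots,s_m^{\pm1}]$ therefore has $\nu(h)=0$. For coefficients $h_a$ in this ring we get $\nu(\sum_a s_1^ah_a)=e\min\{a:h_a\ne0\}$, which is the claim. ∎

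We use two known facts about $g$-vectors.

* **(G1)** [FZ, GHKK] The Laurent expansion of a cluster variable $u$ is $x^pF(\hat y)$. Here $F$ has nonnegative coefficients and constant term $1$, and the first $n$ entries of $p$ form the $g$-vector $g(u)$.
* **(G2)** [Yu, Theorem 1.2] For a marked surface and any initial seed, the closure of the union of the $g$-vector cones is $\mathbb R^n$, unless the surface is closed with exactly one puncture. In that case it is the half-space $\{\sum_i g_i\ge0\}$.

**Proposition 3.3.** *The chart $L$ is volume preserving under each of the hypotheses (a), (b), (c), (i), (ii).*

*Proof.* Suppose not, and take $\nu$ as in Lemma 3.2. It is nonnegative on $A$ and vanishes on the frozen variables. Take any seed as initial, and put $w=(\nu(x_1),\dots,\nu(x_n))\ne0$. By (G1),
$$0\le\nu(u)\le w\cdot g(u)\quad\text{for every cluster variable }u.$$
So all $g$-vector cones lie in a half-space. This contradicts (b) and (i). It also contradicts (a), because an acyclic matrix has a reddening sequence (see Step 1 in Section 5).

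By (G2), the only remaining case of (c) is a closed surface with one puncture, where $n\ge3$. There (G2) forces $w$ to be a positive multiple of $(1,\dots,1)$. This holds in every seed, so all cluster variables vanish on $\{\varpi=0\}$. As $L=A[1/f]$, the function field of this divisor is generated by the frozen variables. Its transcendence degree is then at most $m-n<m-1$, a contradiction.

Assume (ii). A monomial valuation in $x$ satisfies $\nu(u+u')=\min(\nu(u),\nu(u'))$ on subtraction-free expressions in $x$. The $z_i$ are such expressions, and $\nu(z_i)=0$. So $\nu$ vanishes on all subtraction-free expressions in $z$, including the $x_i$. This contradicts $w\neq0$. ∎

## 4. The cone of a chart

### Theta functions

Gross, Hacking, Keel and Kontsevich [GHKK] attach to $B$, with principal coefficients $y_j$, theta series
$$\vartheta_g=x^gF_g(Y_1,\dots,Y_n),\qquad g\in\mathbb Z^n,\qquad Y_j=y_j\prod_{i\le n}x_i^{b_{ij}}.$$
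Each $F_g$ is a power series with nonnegative integer coefficients and constant term $1$.

For $p\in\mathbb R^m$ let $\bar p\in\mathbb R^n$ be its first $n$ entries. Let $\Theta$ be the set of $p\in\mathbb Z^m$ for which $F_{\bar p}$ is a polynomial. For $p\in\Theta$ put
$$\theta_p=x^pF_{\bar p}(\hat y_1,\dots,\hat y_n).$$
These are the theta functions of $\tilde B$ with the principal coefficients specialized to $1$. Facts (T1) and (T2) below are from [GHKK, Theorems 0.3, 4.9 and 7.5].

* **(T1)** Each $\theta_p$ is an integer Laurent polynomial in every seed. If $p\in\mathbb Z^m$ and $\bar p=\sum_{i\le n} b_i\,g(x_{i;t})$ with all $b_i\ge0$, then $p\in\Theta$, and $\theta_p$ is $\prod_{i\le n}x_{i;t}^{b_i}$ times a frozen monomial.
* **(T2)** For $p,p'\in\Theta$ there is a finite expansion, with indices in $\Theta$,
$$\theta_p\theta_{p'}=\sum_{v\in\mathbb N^n}\alpha(\bar p,\bar p';v)\,\theta_{p+p'+\tilde Bv}.$$
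The $\alpha(\bar p,\bar p';v)$ are nonnegative integers, and $\alpha(\bar p,\bar p';0)=1$.
* **(T3)** (Valuative independence after specialization of coefficients [CMMM, Theorems 1.1(1) and 1.3].) The $\theta_p$ are linearly independent. For every monomial valuation $\nu$ in $x$ with integer weight and every finite sum,
$$\nu\Big(\sum c_p\theta_p\Big)=\min\{\nu(\theta_p):c_p\neq0\}.$$

By (T1) and (T2), $A$ lies in the span of the $\theta_p$. By (T3), if $\theta_p$ occurs in the expansion of $h\in A$, then $N(\theta_p)\subseteq N(h)$. Positivity gives
$$p\in N(\theta_p),\qquad N(\theta_{p+p'})\subseteq N(\theta_p\theta_{p'})=N(\theta_p)+N(\theta_{p'}).\tag{4.1}$$

### The cone

Let $L=A[1/f]$ be a volume preserving chart. Define
$$\Pi=\{p\in\Theta:\ N(\theta_p)\subseteq N(h)\text{ for some }h\in A\cap L^\times\}.$$
By Lemma 3.1,
$$p\in\Pi\ \text{ and }\ \theta_p\in A\quad\Longrightarrow\quad\theta_p\in L^\times.\tag{4.2}$$

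**Lemma 4.1.** *The set $\Pi$ is closed under addition and spans $\mathbb R^m$.*

*Proof.* Closure under addition follows from (4.1).

The element $f$ is a unit of $L$, and $z_if^r\in A$ for large $r$. So $A\cap L^\times$ contains $m$ monomials $h_1,\dots,h_m$ in $z$ with linearly independent exponents. For each $r$, the $r^m$ products $\prod h_i^{a_i}$ with $0\le a_i<r$ are linearly independent. Their Newton polytopes lie in a ball of radius $Cr$ about $0$, with $C$ independent of $r$.

By (T3) and (4.1), these products lie in the span of the $\theta_p$ with $p\in\Pi$ and $|p|\le Cr$. If $\Pi$ lay in a hyperplane, there would be only $O(r^{m-1})$ such $p$. ∎

Let $\sigma\subseteq\mathbb R^n$ be the interior of the convex cone generated by $\bar\Pi=\{\bar p:p\in\Pi\}$. By Lemma 4.1, $\sigma$ is nonempty, and every rational point of $\sigma$ has a positive integer multiple in $\bar\Pi$.

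**Lemma 4.2.** *If $\sigma$ meets the interior of the $g$-vector cone of a seed $t$, then $L=L_t$.*

*Proof.* Some $p\in\Pi$ has $\bar p$ in that interior. By (T1), $\theta_p=x_t^b$ with $b_1,\dots,b_n>0$. It lies in $A$, so it is a unit of $L$ by (4.2). Apply Lemma 2.1(2). ∎

**Proof of Theorem A in cases (b) and (c).** By Lemma 2.2 it suffices to prove the statement about charts. Every chart is volume preserving by Proposition 3.3. In case (b), Lemma 4.2 applies at once.

By (G2) it remains to treat a closed surface with one puncture. Its triangulations have no self-folded triangles, and each triangle contributes an oriented 3-cycle to the quiver. So every column of $B$ has sum $0$.

By (G1) and (G2), each cluster variable $u$ is then homogeneous in $x_1,\dots,x_n$ of total degree $\sum_ig_i(u)\ge0$. So the Newton polytope of every element of $A$ lies in $\{\sum_{i\le n}p_i\ge0\}$. By (4.1), $\sigma$ lies in the half-space $\{\sum_i g_i\ge0\}$. The $g$-vector cones are dense there, so Lemma 4.2 applies. ∎

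## 5. The acyclic case

Choose an acyclic initial seed, numbered so that $b_{ij}\ge0$ for $i<j\le n$. We use Muller's theorem [Mu]:

* **(M)** For an acyclic seed, with frozen variables inverted, every element that is an integer Laurent polynomial in all seeds lies in the cluster algebra.

In particular, $\theta_p\in A$ for all $p\in\Theta$.

Choose positive integers $d_i$ with $b_{ij}d_j=-b_{ji}d_i$. Put
$$\langle v,\xi\rangle=\sum_i v_i\xi_i/d_i,\qquad\{v,v'\}=\langle v,Bv'\rangle .$$
The second form is skew-symmetric. Let $\mathfrak D$ be the cluster scattering diagram of $B$ with principal coefficients, drawn in $\mathbb R^n$; see [GHKK] and [Na, Part III]. It is consistent, and finite modulo each degree in $Y$. We need three facts from [GHKK].

* **(S1)** (Theorems 1.12 and 1.13.) One can choose $\mathfrak D$ so that each wall is a rational polyhedral cone spanning a hyperplane $v^\perp$, with function $(1+Y^v)^c$, where $0\neq v\in\mathbb N^n$ and $c$ is a positive integer. We have $Bv\ne0$ unless $v$ is a multiple of some $e_i$, because a wall with $Bv=0$ is incoming and only the initial walls are incoming.
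* **(S2)** (Definition-Lemma 6.2 and Proposition 6.4.) Fix a generic point sufficiently close to $g+g'+Bv$. Consider the pairs of broken lines ending there, with initial exponents $g$ and $g'$, whose final monomials have product a scalar multiple of $x^{g+g'}Y^v$. These scalars are positive, and their sum is $\alpha(g,g';v)$.
* **(S3)** (Lemma 2.10 and Theorem 2.13.) No wall meets the interior of a $g$-vector cone. The wall-crossing at a general point of each of its facets is nontrivial. Each facet is shared with the $g$-vector cone of the adjacent seed, which lies on the other side.

**Lemma 5.1.** *For a volume preserving chart, no wall meets $\sigma$.*

*Proof.* Let $p,p'\in\Pi$. By (M) and (4.2), $\theta_p\theta_{p'}$ is a unit of $L$. By (4.1) and Lemma 3.1, it is a scalar multiple of $\theta_{p+p'}$. So (T2) and linear independence give
$$\alpha(\bar p,\bar p';v)=0\quad\text{whenever }\tilde Bv\ne0.\tag{5.1}$$

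Suppose that a wall $\mathfrak d$ with function $(1+Y^v)^c$ meets $\sigma$. Since $\tilde B$ has no zero column, (S1) gives $\tilde Bv\ne0$. Choose a rational point $\xi\in\sigma$ in the relative interior of $\mathfrak d$, and a small rational vector $\eta$ with $\langle v,\eta\rangle>0$.

For a large and sufficiently divisible integer $r$, both $g=r(\xi+\eta)$ and $g'=r(\xi-\eta)$ lie in $\bar\Pi$. Since $\langle v,Bv\rangle=0$, the point $g+g'+Bv=2r\xi+Bv$ lies in the relative interior of $\mathfrak d$ for large $r$.

Take a generic point $\zeta$ very close to this point, with $\langle v,\zeta\rangle<0$. Since $\langle v,g+Bv\rangle>0$, the ray $\zeta+\mathbb R_{\ge0}(g+Bv)$ crosses $\mathfrak d$. So there is a broken line that comes in with velocity $-g$, bends once at $\mathfrak d$, and ends at $\zeta$ carrying a positive multiple of $x^gY^v$. Pair it with the straight broken line of exponent $g'$. By (S2), $\alpha(g,g';v)>0$, contradicting (5.1). ∎

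Case (a) of Theorem A now follows from Proposition 3.3, Lemmas 5.1, 4.2 and 2.2, and the next proposition.

**Proposition 5.2.** *For acyclic skew-symmetrizable $B$, a nonempty open subset of $\mathbb R^n$ that meets no wall meets the interior of a $g$-vector cone.*

For skew-symmetric $B$, the link between walls and semistable representations is due to Reineke [Re2] and Bridgeland [Br]. We follow their argument and combine it with folding.

*Proof.* **Step 1: a factorization.** Let $\mathfrak g=\prod_{0\ne v\in\mathbb N^n}\mathbb QX_v$, with bracket $[X_v,X_{v'}]=\{v,v'\}X_{v+v'}$. It acts by the derivations $X_v(x^g)=\langle v,g\rangle x^gY^v$, $X_v(y_j)=0$. The wall-crossings of $\mathfrak D$ lie in $\exp\mathfrak g$. Crossing $e_i^\perp$ at a general point, from the positive side, gives
$$\Psi_i=\exp\Big(d_i\sum_{r\ge1}\frac{(-1)^{r+1}}{r^2}X_{re_i}\Big):\quad x^g\mapsto x^g(1+Y_i)^{g_i}.$$

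Mutate at $n,n-1,\dots,1$ in turn. At each step the column being mutated is nonnegative, including its principal coefficient part. So the $g$-vector $e_i$ is replaced by $-e_i$. The successive $g$-vector cones are therefore orthants, and the last is the negative one. The path-ordered product from the positive to the negative orthant is thus
$$\Phi=\Psi_1\Psi_2\cdots\Psi_n .$$

For $\xi\in\mathbb R^n$, split $\mathfrak g=\mathfrak g_+\oplus\mathfrak g_0\oplus\mathfrak g_-$ according to the sign of $\langle v,\xi\rangle$. By induction on degree there is a unique factorization $\Phi=\Phi_+\Phi_0\Phi_-$ with factors in the corresponding groups. Put
$$W=\{\xi:\Phi_0\ne1\}.$$

Compute $\Phi$, modulo any fixed degree, along a small generic perturbation of the path $\xi-s(1,\dots,1)$, $s\in\mathbb R$. This path first crosses walls with $\langle v,\xi\rangle<0$, then walls with $\langle v,\xi\rangle=0$ near $\xi$, and then walls with $\langle v,\xi\rangle>0$. So $\Phi_0$ is the product of the crossings near $\xi$.

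Hence an open set that meets no wall is disjoint from $\overline W$. By (S3), the boundary of each $g$-vector cone lies in $\overline W$. So the interior of each $g$-vector cone is a connected component of $\mathbb R^n\setminus\overline W$. We must show that there are no other components.

**Step 2: unfolding.** Let $Q$ be the acyclic quiver with vertices $(i,a)$, $a\in\mathbb Z/d_i$, and the following arrows. For $i<j$ and $a\equiv a'$ modulo $\gcd(d_i,d_j)$, there are $b_{ij}d_j/\operatorname{lcm}(d_i,d_j)$ arrows $(j,a')\to(i,a)$. The shift $a\mapsto a+1$ defines an automorphism $\gamma$ of $Q$ of finite order.

For a dimension vector $\beta$ of $Q$, put $\pi(\beta)_i=\sum_a\beta_{(i,a)}$. Call a representation $M$ *$\xi$-semistable* if $\langle\pi\underline{\dim}M,\xi\rangle=0$ and $\langle\pi\underline{\dim}M',\xi\rangle\le0$ for all subrepresentations $M'$.

Let $\chi$ be the Euler form of $Q$. Define $\mathfrak g^Q$ in the same way as $\mathfrak g$, using the form $\{\beta,\beta'\}_Q=\chi(\beta,\beta')-\chi(\beta',\beta)$. Define $\Psi_{(i,a)}$ by the formula for $\Psi_i$ without the factor $d_i$. Put
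$$\Phi^Q=\prod_a\Psi_{(1,a)}\cdots\prod_a\Psi_{(n,a)}.$$
Factors with the same $i$ commute, so $\Phi^Q$ is $\gamma$-invariant.

For $i<j$ there are $b_{ij}d_j=d_id_j\{e_i,e_j\}$ arrows from the vertices over $j$ to those over $i$. So the average of $\{\beta,\gamma^r\beta'\}_Q$ over $r$ equals $\{\pi\beta,\pi\beta'\}$. Therefore $X_\beta\mapsto X_{\pi\beta}$ is a Lie homomorphism on the $\gamma$-invariant part of $\mathfrak g^Q$. It sends $\Phi^Q$ to $\Phi$.

Factor $\Phi^Q=\Phi^Q_+\Phi^Q_0\Phi^Q_-$ according to the sign of $\langle\pi\beta,\xi\rangle$. By uniqueness, the factors are $\gamma$-invariant and $\Phi^Q_0$ maps to $\Phi_0$.

**Step 3: semistable representations.** Let $K=\overline{\mathbb F}_2$. We claim that $\xi\in W$ if and only if $Q$ has a nonzero $\xi$-semistable representation over $K$.

Work in the completed quantum torus over $\mathbb Q(q)$ with product $\tau^\beta\tau^{\beta'}=q^{-\chi(\beta',\beta)}\tau^{\beta+\beta'}$. Let $R_\beta$ be the representation space of dimension vector $\beta$, and $G_\beta$ its base change group. Put
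$$E=\sum_\beta\frac{|R_\beta(\mathbb F_q)|}{|G_\beta(\mathbb F_q)|}\,\tau^\beta .$$
The Hall algebra identities of [Re1, Re2] give two factorizations of $E$. First, $E$ is the product over the vertices, in the order used for $\Phi^Q$, of the series
$$\sum_{r\ge0}\frac{\tau^{re}}{|GL_r(\mathbb F_q)|}=\exp\sum_{r\ge1}\frac{(-1)^{r+1}(\tau^e)^r}{r(q^r-1)},$$
where $e$ is the unit vector of the vertex. Second, the Harder–Narasimhan filtration gives $E=E_+E_0E_-$, factored according to the sign of $\langle\pi\beta,\xi\rangle$. Here $E_0$ is the same sum as $E$, with $R_\beta$ replaced by its $\xi$-semistable locus.

The elements $\tau^\beta/(q-1)$, $\beta\neq0$, span a Lie algebra over $\mathbb Q[q]_{(q-1)}$ whose completion specializes to $\mathfrak g^Q$ at $q=1$. The first factorization shows that $E$ lies in the group of this completion and specializes to $\Phi^Q$. By uniqueness of factorization, $E_0$ also lies in this group, and it specializes to $\Phi^Q_0$.

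If there is no nonzero semistable representation over $K$, then $E_0=1$ for all $q=2^r$, hence identically. So $\Phi_0=1$.

Otherwise let $\ell$ be the least total dimension of one. In total dimension $\ell$, semistable representations are stable. So their moduli spaces $M_\beta$ are smooth and projective [Ki, Re1]. The series $\log E_0$ starts in degree $\ell$, and in that degree the coefficient of $\tau^\beta/(q-1)$ is $|M_\beta(\mathbb F_q)|$.

This count is a rational function of $q$ with integer values at all $q=2^r$, so it is a polynomial. By the Weil conjectures its coefficients are Betti numbers of $M_\beta$, as in [Re1, §6]. Its value at $q=1$ is therefore positive when $M_\beta\ne\emptyset$.

So the degree $\ell$ part of $\log\Phi^Q_0$ is nonzero and has nonnegative coefficients. Its image in $\mathfrak g$ is then nonzero, and $\Phi_0\neq1$. This proves the claim.

**Step 4: connectedness.** Let $H$ be the fixed ring in $KQ$ of the map $\lambda\cdot\text{path}\mapsto\lambda^2\cdot\gamma(\text{path})$. It is a finite-dimensional hereditary $\mathbb F_2$-algebra with $H\otimes K=KQ$. It has $n$ simple modules $S_i$, and $S_i\otimes K=\bigoplus_aS_{(i,a)}$ [DD]. The weight $\xi$ becomes the linear form $[S_i]\mapsto\xi_i$.

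Harder–Narasimhan filtrations are unique, so they descend. Hence an $H$-module $M$ is $\xi$-semistable if and only if $M\otimes K$ is. Moreover, a semistable $KQ$-module is defined over a finite field, and restriction of scalars gives an $H$-module. The base change of that module is a sum of Galois twists of the original one, and these are semistable because the weight is $\gamma$-invariant. By Step 3,
$$W=\{\xi:\text{ there is a nonzero $\xi$-semistable $H$-module}\}.$$

By Asai's theorem [As, Theorem 1.4], valid over any field, the components of $\mathbb R^n\setminus\overline W$ are exactly the open simplicial cones of the basic two-term silting complexes of $H$. These complexes correspond to support tilting modules, compatibly with mutation [AIR]. Since $H$ is hereditary, any two of them are connected by mutations [Hu]. So any two components are joined by a chain of components in which consecutive ones share a facet.

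Suppose that a component shares a facet with a $g$-vector cone. By (S3) it meets the interior of the adjacent $g$-vector cone, and so it equals that interior. By induction along chains, every component is the interior of a $g$-vector cone. ∎

This completes the proof of Theorem A.

## 6. Proofs of the remaining results

**Proof of Corollary B.** Let $\varphi:A_R(B)\to A_R(B')$ be an isomorphism. If $R=\mathbb Z$, tensor with $k=\mathbb Q$. By Theorem A and Lemma 2.1(1), there is a seed $t$ such that, after renumbering,
$$\varphi(x_i)=s_ix'_{i;t}\quad(s_i\in k^\times),\qquad\varphi(\hat y_j)=(\hat y'_{j;t})^{\pm1},$$
and $B'_t=B$ up to a sign on each component. The second equation gives $\prod_is_i^{b_{ij}}=1$. If $R=\mathbb Z$, the Laurent phenomenon applied to $\varphi(x_i)$ and $\varphi^{-1}(x'_{i;t})$ gives $s_i^{\pm1}\in\mathbb Z$. So $s\in T$ in all cases.

Changing the sign of a component changes no exchange relation. This gives the converse in (1), and (1) is proved.

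Now let $B'=B$. The same remark shows that $x_i\mapsto x_{i;t}$ is a cluster automorphism. So $\varphi$ is a cluster automorphism composed with the scaling by $s$. Conversely, each $s\in T$ fixes all $\hat y_j$, so by (G1) it rescales every cluster variable and is an automorphism.

Thus $T$ is the group of automorphisms that rescale every cluster variable, and it is normalized by $\operatorname{Aut}_{cl}$. Proportional cluster variables have the same $g$-vector by (T1) and (T3), so they are equal. Hence $T\cap\operatorname{Aut}_{cl}=1$. ∎

**Proof of Theorem C.** We use two results of Cao and Li.

* [CL1, Proposition 3.2 of the arXiv version] For cluster variables $u,u'$ there are a seed $t$ containing $u$ and a monomial $\mu$ in the expansion of $u'$ in $x_t$ with two properties. All cluster variables of $t$ other than $u$ have nonnegative exponent in $\mu$. If $u'$ is not in $t$, the exponent of $u$ in $\mu$ is negative.
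* [CL2] If any two members of a set of cluster variables lie in a common cluster, then the whole set lies in one cluster.

The chart $L$ is volume preserving by Proposition 3.3. Let $u,u'$ be cluster variables invertible in $L$, and take $t$ and $\mu$ as above. For large $r$ we have $u^r\mu\in A$ and $N_t(u^r\mu)\subseteq N_t(u^ru')$. By Lemma 3.1, $\mu\in k^\times u'\subset A$. By Lemma 2.1(1), the exponent of $u$ in $\mu$ is nonnegative, so $u'$ belongs to $t$. Hence the set $S$ of cluster variables invertible in $L$ lies in one cluster.

Suppose $|S|\ge n-2$. If $|S|=n$, apply Lemma 2.1(2). Otherwise freeze and invert $S$ in a seed containing it, and let $A^\dagger$ be the resulting cluster algebra. Then $A^\dagger\subseteq L$. The rank of $A^\dagger$ is at most $2$, so it is acyclic.

Every cluster variable of $A$ is an integer Laurent polynomial in each seed of $A^\dagger$, so $A\subseteq A^\dagger$ by (M). Hence $L=A^\dagger[1/f]$ is a chart of $A^\dagger$. By Theorem A(a), it is the Laurent ring of a seed of $A^\dagger$, and so of a seed of $A$. ∎

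**Proof of Corollary D.** (1) "Only if" is the positive Laurent phenomenon [GHKK]. Conversely, let $z$ consist of the $n$ given variables and the frozen variables. These $m$ elements generate the fraction field of $A$, so they are algebraically independent. Then $k[z^{\pm1}]=A[1/(z_1\cdots z_n)]$ is a chart, and it satisfies (ii) if the coefficients are nonnegative integers. Apply Theorem C.

(2) Apply Theorem C to the chart $k[z^{\pm1}]$, and then Lemma 2.2. ∎
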